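\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,dsfont,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hinf}{O(h^\infty)}

\begin{document}

\title{The fractal Weyl law fails for anisotropic trapped sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the \emph{fractal Weyl law} for scattering resonances. In every odd dimension $n\ge3$ we construct smooth, compactly supported perturbations of the Euclidean metric whose trapped set is hyperbolic and Ahlfors regular, of any prescribed dimension $2\delta+1\in(1,n-1)$. In every strip they have only $O(T^{1+\varepsilon})$ resonances up to frequency $T$, in place of the conjectured $T^{1+\delta}$. The cause is \emph{anisotropy}: the future and the past of a trapped geodesic are recorded at different rates. We also consider the anisotropic quantum open baker's maps of Jin--Zhang--Zhang \cite{JZZ}, with the same Planck constant in both directions. We bound their number of eigenvalues using the \emph{Hausdorff} dimension of the Bedford--McMullen carpet, which is usually smaller than its Minkowski dimension.
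\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two conjectures organize the spectral theory of open chaotic systems (see \cite{No,Zw2}). The first predicts a strip free of high-frequency resonances. The second, the fractal Weyl law, predicts that the number of resonances in a wider strip grows like a power of the frequency, with an exponent determined by the dimension of the trapped set. Most of the evidence for both comes from systems with a single expansion rate at each point. In higher dimensions there are several rates. Jin--Zhang--Zhang \cite{JZZ} recently studied a baker's map with two rates and confirmed the first conjecture for it, under a condition on the alphabet.

In this paper we ask what anisotropy does to the second conjecture. We find that the conjecture is false, already for a Laplacian on $\R^3$.

\vskip2mm
\noindent\textbf{Notation.} Products and quotients of vectors in $\R^2$ are taken componentwise. We write $A=\hinf$ if $\|A\|\le C_mh^m$ for every $m$, and $X\asymp Y$ if $C^{-1}Y\le X\le CY$. The Weyl quantization is $\Op$. For $0\le\nu<\frac12$, the class $S_\nu$ consists of the symbols with $|\partial^\alpha c|\le C_\alpha h^{-\nu|\alpha|}$. We use its calculus and Egorov's theorem for bounded times as in \cite{Zw1}.

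\subsection{Failure of the fractal Weyl law}
Let $n\ge3$ be odd, and let $g$ be a smooth Riemannian metric on $\R^n$ that is Euclidean outside a compact set. Its \emph{resonances} are the poles of the meromorphic continuation of $(-\Delta_g-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ from $\operatorname{Im}\lambda>0$ to $\mathbb C$. Counting with multiplicity, put
\[
\mathcal N_g(T,\gamma)=\#\{\text{resonances }\lambda:\ |\operatorname{Re}\lambda|\le T,\ \operatorname{Im}\lambda\ge-\gamma\}.
\]
The \emph{trapped set} $K\subset S^*\R^n$ is the union of the geodesics that are bounded in both time directions. It is \emph{Ahlfors regular of dimension $D$} if it carries a measure that gives mass $\asymp r^D$ to every ball of radius $r\le1$ centered on $K$. In that case $K$ has pure dimension $D$, and its Hausdorff and Minkowski dimensions both equal $D$.

Suppose that the geodesic flow is uniformly hyperbolic on $K$, and that $K$ has pure dimension $2\delta+1$. Then $\mathcal N_g(T,\gamma)\le C_\gamma T^{1+\delta}$ by Sj\"ostrand--Zworski \cite{SZ2}. The \emph{fractal Weyl law} \cite{LSZ,No,Zw2} is the conjecture that this bound is attained:
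\begin{equation}\label{eq:FWL}
\mathcal N_g(T,\gamma)\asymp T^{1+\delta}\quad\text{as }T\to\infty,\qquad\text{for $\gamma$ large enough.}
\end{equation}
Our first main result shows that \eqref{eq:FWL} can fail by almost the whole power $T^\delta$.

\begin{theorem}[Failure of the fractal Weyl law]\label{thm:main}
Let $n\ge3$ be odd, $0<\delta<\frac{n-2}2$ and $\varepsilon>0$. There is a smooth metric $g$ on $\R^n$, Euclidean outside a compact set, such that:
\begin{itemize}
\item the trapped set is uniformly hyperbolic and Ahlfors regular of dimension $2\delta+1$;
\item for every $\gamma>0$ and $T\ge1$,
\[
\mathcal N_g(T,\gamma)\le C_\gamma T^{1+\varepsilon}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The exponent $1+\delta$ comes from covering the trapped set by balls of radius $T^{-1/2}$. Cells of other shapes can be much more efficient. Our metric lives on $\R^2_x\times\R^{n-2}_z$, and its trapped geodesics are coded by two-sided sequences. On one of the two components of $K$, the future of the sequence is recorded in the slowly expanding variable $z$, which makes the dimension large. The past leaves no trace in the dual variable $\zeta$. So the whole range of $z$ costs essentially one quantum state. Time reversal gives the same conclusion on the other component.
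\end{remark}

\begin{remark}
The metrics are not generic. The theorem does not decide \eqref{eq:FWL} for generic metrics, for surfaces, or for convex obstacles, and it makes no claim about spectral gaps. We use that $n$ is odd only in Proposition~\ref{prop:reduction}.
\end{remark}

\subsection{Anisotropic quantum baker's map}
Fix a base $\mathbf M=(M_1,M_2)$ with $M_1>M_2\ge2$, a non-empty alphabet $\mathcal A\subset\mathbb Z_{M_1}\times\mathbb Z_{M_2}$, and a cutoff $\chi\in C_c^\infty((0,1)^2;[0,1])$. For $N$ divisible by $M_1M_2$, let $\mathbf N=(N,N)$. Following \cite{JZZ}, define on $\ell^2(\mathbb Z_N^2)$
\[
B_N=\sum_{\mathbf a\in\mathcal A}B^{\mathbf a},\qquad
B^{\mathbf a}=\mathcal F_{\mathbf N}^*\,\Pi_{\mathbf a}^*\,\chi_{\mathbf N/\mathbf M}\,\mathcal F_{\mathbf N/\mathbf M}\,\chi_{\mathbf N/\mathbf M}\,\Pi_{\mathbf a}.
\]
Here $\mathcal F$ is the unitary discrete Fourier transform, $\chi_{\mathbf N/\mathbf M}$ is multiplication by $\chi(\mathbf l\mathbf M/N)$, and $\Pi_{\mathbf a}u(\mathbf l)=u(\mathbf l+\mathbf aN/\mathbf M)$ for $\mathbf l\in\mathbb Z_{N/M_1}\times\mathbb Z_{N/M_2}$. The choice in \cite{JZZ} is $\mathbf N=(M_1^k,M_2^k)$. Ours gives both directions the same Planck constant, as in scattering problems.

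The classical trapped set is $\mathbf X\times\mathbf X$, where $\mathbf X$ is the Bedford--McMullen carpet, the attractor of the maps $S_{\mathbf a}(\mathbf x)=(\mathbf x+\mathbf a)/\mathbf M$ with $\mathbf a\in\mathcal A$. Let $t_r$ be the number of letters with second coordinate $r$, let $s$ be the number of nonzero $t_r$, and put $\alpha=\log M_2/\log M_1$. By \cite{Be,Mc},
\[
\dim_H\mathbf X=\log_{M_2}\sum_rt_r^\alpha,\qquad
\dim_M\mathbf X=\log_{M_2}s+\log_{M_1}(|\mathcal A|/s).
\]
The first number is strictly smaller than the second unless all nonzero $t_r$ are equal. The usual covering argument leads to the count $N^{\dim_M\mathbf X}$. Our second main result improves on this at every depth.

\begin{theorem}[Weyl bound for BM carpets]\label{thm:baker}
For all $r>0$ and $\varepsilon>0$, the operator $B_N$ has at most $C_{r,\varepsilon}N^{\dim_H\mathbf X+\varepsilon}$ eigenvalues of modulus at least $r$, counted with algebraic multiplicity.
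\end{theorem}

Thus the Minkowski form of the fractal Weyl law fails for every carpet whose non-empty rows have unequal sizes. We do not know whether the Hausdorff exponent is attained.

\subsection{Background and related works}
Fractal upper bounds for resonances go back to Sj\"ostrand \cite{Sj}. They were developed by Guillop\'e--Lin--Zworski \cite{GLZ}, Sj\"ostrand--Zworski \cite{SZ2}, Datchev--Dyatlov \cite{DD} and Nonnenmacher--Sj\"ostrand--Zworski \cite{NSZ}. For baker's maps in one dimension see Dyatlov--Jin \cite{DJ} and Li \cite{Li}. The conjecture that these bounds are sharp is supported by numerical work, including \cite{LSZ} for three discs and \cite{EMW} for four balls in $\R^3$.

Smaller exponents are known in strips of \emph{limited} width; see Naud \cite{Na}, Dyatlov \cite{Dy}, and the recent papers of Cunningham \cite{Cu} and Soares \cite{So}. These results are compatible with \eqref{eq:FWL}. The closest precedent for our results is the observation of Nonnenmacher--Zworski \cite{NZ} that a Walsh-quantized baker's map can have too few eigenvalues when a minor of the Fourier matrix vanishes. As far as we know, a failure of \eqref{eq:FWL} by a power has not been shown before for a differential operator with a compact hyperbolic trapped set.

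We borrow several ideas. Counting eigenvalues through approximations of finite rank is standard; compare \cite{NSZ,DJ}. Faure--Tsujii \cite{FT} used squeezed phase space cells to improve Weyl bounds for Ruelle resonances. The averaging in Section~\ref{sec:baker} mirrors McMullen's upper bound for $\dim_H\mathbf X$. The planar system in Section~\ref{sec:metric} is an anti-integrable limit \cite{AA} of the type used by Knauf \cite{Kn}.

\subsection{Structure of the paper}
Section~\ref{sec:reduction} reduces counting to a bound on the rank of the propagator at logarithmic times. Section~\ref{sec:baker} proves Theorem~\ref{thm:baker}. Section~\ref{sec:metric} constructs the metric and determines its trapped set. Section~\ref{sec:prop} proves the rank bound for this metric, and with it Theorem~\ref{thm:main}. The key point there is a Killing field that exists only locally and is multiplied by a constant on each turn around the trapped set.

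\section{Reduction principle for resonance counting}\label{sec:reduction}

\begin{definition}
A family of operators $B=B(h)$ has \emph{essential rank} at most $r(h)$ if it is the sum of an operator of rank at most $r(h)$ and an operator that is $\hinf$.
\end{definition}

Essential rank is subadditive. It does not increase under composition with operators of norm $O(h^{-C})$.

\begin{lemma}[Essential rank]\label{lem:rank}
Assume that $\|B\|\le C$.
\begin{enumerate}
\item[(a)] Suppose that $\|B\|\le1$ and that $B$ has essential rank at most $r$. Let $E$ be a finite-dimensional invariant subspace on which all eigenvalues have modulus at least $h^C$. Then $\dim E\le2r$ for small $h$.
\item[(b)] If $B=B'B+\hinf$, then $B$ has essential rank at most $4\|B'\|_{\rm HS}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The singular values of $B|_E$ are at most $1$, and all but $r$ of them are at most $h^{2C+1}$. If $d=\dim E>2r$, then $h^{Cd}\le|\det B|_E|\le h^{(2C+1)d/2}$, which is false.

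(b) Write $B'=B_1+B_2$ with $\operatorname{rank}B_1\le4\|B'\|_{\rm HS}^2$ and $\|B_2\|\le\frac12$. Then $B=(I-B_2)^{-1}B_1B+\hinf$.
\end{proof}

Fix $\Psi\in C_c^\infty((\frac13,3))$ equal to $1$ on $[\frac12,2]$.

\begin{proposition}[Reduction]\label{prop:reduction}
Let $g$ be a smooth metric on $\R^n$, with $n\ge3$ odd, that is Euclidean outside a compact set. Let $A>0$. Suppose that for every real $\phi\in C_c^\infty(\R^n)$ there is a time $0\le t(h)=O(\log\frac1h)$ such that
\begin{equation}\label{eq:cutprop}
\phi\,e^{-it(h)\sqrt{-\Delta_g}}\,\Psi\bigl(h\sqrt{-\Delta_g}\bigr)\,\phi:\ L^2\to L^2
\end{equation}
has essential rank $O(h^{-A})$. Then $\mathcal N_g(T,\gamma)\le C_{\gamma,\mu}T^{A+\mu}$ for all $\gamma,\mu>0$.
\end{proposition}

\begin{proof}
We recall the Lax--Phillips theory; see \cite{LP}, and \cite{SZ1} for general compactly supported perturbations and for multiplicities. Let $g$ be Euclidean outside the ball of radius $r_0$. Let $\mathcal U(t)=e^{-it\Lambda}$ be the unitary wave group on the energy space, and let $\mathcal U_0(t)$ be the free one. Let $\Pi_\pm$ be the orthogonal projections onto the complements of the outgoing and incoming subspaces.

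Then $Z(t)=\Pi_+\mathcal U(t)\Pi_-$ is a contraction semigroup on $\operatorname{Ran}\Pi_+\cap\operatorname{Ran}\Pi_-$. A resonance $\lambda\neq0$ of multiplicity $m$ gives an $m$-dimensional generalized eigenspace of its generator, on which $Z(t)$ has the eigenvalue $e^{-i\lambda t}$. Moreover,
\[
Z(t+4r_0)=\Pi_+\mathcal M\,\mathcal U(t)\,\mathcal M\Pi_-\quad(t\ge0),\qquad\mathcal M=\mathcal U(2r_0)-\mathcal U_0(2r_0).
\]
By finite speed of propagation, $\mathcal M=\phi_0\mathcal M\phi_0$ for a suitable $\phi_0\in C_c^\infty$.

We may assume that $\mu<1$. Put $T=1/h$ and $\tau=T^{\mu-1}$. Take $\beta_0\in C_c^\infty((0,1))$ with $\beta_0\ge0$ and $\int\beta_0=1$. Let $\phi=1$ on a large neighborhood of $\supp\phi_0$, let $t=t(h)$ be the corresponding time, and set
\[
\mathcal Z=\int\beta_0(s)e^{iT\tau s}Z(t+4r_0+\tau s)\,ds
=\Pi_+\mathcal M\phi_0\,e^{-it\Lambda}\widehat{\beta_0}\bigl(\tau(\Lambda-T)\bigr)\,\phi_0\mathcal M\Pi_- .
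\]
Clearly $\|\mathcal Z\|\le1$. Since $\widehat{\beta_0}$ decays rapidly, inserting $\Psi(h\Lambda)^2$ in the middle changes $\mathcal Z$ by $\hinf$.

The middle factor is then a $2\times2$ matrix with entries $e^{-it\sqrt{-\Delta_g}}\Psi(h\sqrt{-\Delta_g})G$, where
\[
G=h^{j}\int\beta_0(s)e^{iT\tau s}e^{-i\tau s\sqrt{-\Delta_g}}\Psi_1\bigl(h\sqrt{-\Delta_g}\bigr)\,ds,
\]
with $j\in\{-1,0,1\}$ and $\Psi_1\in C_c^\infty((0,\infty))$. Propagation for times at most $1$ gives $G\phi_0=\phi G\phi_0+\hinf$. So each entry, cut off by $\phi_0$ on both sides, factors through \eqref{eq:cutprop} up to $\hinf$. These operators are compactly microlocalized, so passing between $L^2$ norms and energy norms costs only a power of $h$. Hence $\mathcal Z$ has essential rank $O(h^{-A})$.

A resonance with $|\operatorname{Re}\lambda-T|\le\frac12T^{1-\mu}$ and $\operatorname{Im}\lambda\ge-\gamma$ gives the eigenvalue $e^{-i\lambda(t+4r_0)}\widehat{\beta_0}(\tau(\lambda-T))$ of $\mathcal Z$. Its modulus is at least $h^{C}$, with $C$ depending on $\gamma$. By Lemma~\ref{lem:rank}(a), there are $O(T^A)$ such resonances. A dyadic interval is covered by $O(T^\mu)$ such windows. We sum over dyadic intervals and use the symmetry $\lambda\mapsto-\bar\lambda$.
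\end{proof}

\section{Weyl bound for the anisotropic baker's map}\label{sec:baker}

In this section $h=1/N$, and $\mu\in(0,1)$ is small. For a word $\mathbf w=(\mathbf a_1,\dots,\mathbf a_m)$ put $B^{\mathbf w}=B^{\mathbf a_m}\cdots B^{\mathbf a_1}$. Let $E_{\mathbf w}$ be the set of $\mathbf j\in\{0,\dots,N-1\}^2$ such that $\mathbf j/N$ is within $N^{\mu-1}$ of the rectangle $S_{\mathbf a_1}\circ\dots\circ S_{\mathbf a_m}([0,1]^2)$.

\begin{lemma}[Propagation]\label{lem:bakerprop}
Uniformly for $m=O(\log N)$, we have $B^{\mathbf w}=B^{\mathbf w}\mathds 1_{E_{\mathbf w}}+\hinf$.
\end{lemma}

\begin{proof}
The nonzero columns of $B^{\mathbf a}$ have indices $\mathbf l+\mathbf aN/\mathbf M$. The entry of such a column in row $\mathbf j$ has modulus
\[
\frac{\sqrt{M_1M_2}}{N^2}\,\chi\Bigl(\frac{\mathbf l\mathbf M}N\Bigr)\,
\Bigl|\sum_{\mathbf m\in\mathbb Z^2}e^{2\pi i\,\mathbf m\cdot(\mathbf j-\mathbf l\mathbf M)/N}\chi\Bigl(\frac{\mathbf m\mathbf M}N\Bigr)\Bigr|.
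\]
By Poisson summation, this is $\hinf$ unless $\mathbf l\mathbf M/N\in\supp\chi$ and $\mathbf j/N$ is within $N^{\mu-1}$ of $\mathbf l\mathbf M/N$ on the torus. Since $\supp\chi$ is compact in the open square, the same distance bound then holds in $\R^2$.

Replace the negligible entries by zero. For each remaining entry, the input position is within $\frac12N^{\mu-1}$ of the image of the output position under $S_{\mathbf a}$. The maps $S_{\mathbf a}$ contract distances by at least $\frac12$, so along a word these errors add up to at most $N^{\mu-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:baker}]
Fix a large integer $Q$, and put
\[
\ell=\Bigl\lceil\frac{\log N}{Q\log M_2}\Bigr\rceil,\qquad Q_1=\lceil\alpha Q\rceil.
\]
Expand $B_N^{Q^2\ell}$ as a sum over words, and cut each word into $Q^2$ blocks of length $\ell$. Sort the words into classes according to the empirical distributions $p_1,\dots,p_{Q^2}$ of the letters in these blocks. The number of classes is $O((\log N)^{C})$, and the number of words is $O(N^C)$.

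Fix a class and an integer $0\le i\le Q^2-Q$. The class is a product over the blocks. So its contribution factors as $B_{>i}B_{\le i}$, where $B_{>i}$ is the sum of $B^{\mathbf w}$ over the words $\mathbf w$ formed by the blocks after the $i$-th.

The rectangle of such a word lies in a square of side $1/N$. This square is determined by the first $Q_1$ blocks of $\mathbf w$ and by the second coordinates of the letters in its next $Q-Q_1$ blocks. Let $H$ denote entropy, and let $\pi p$ be the second marginal of $p$. At most $e^{\ell H(p)}$ words of length $\ell$ have empirical distribution $p$. By Lemma~\ref{lem:bakerprop}, $B_{>i}$ therefore has essential rank at most $CN^{2\mu}e^{\ell\Sigma_i}$, where
\[
\Sigma_i=\sum_{j=i+1}^{i+Q_1}H(p_j)+\sum_{j=i+Q_1+1}^{i+Q}H(\pi p_j).
\]

We are free to choose $i$ for each class. As $i$ varies, a given block occurs at most $Q_1$ times in the first sum and at most $Q-Q_1$ times in the second. Hence
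\[
\min_i\Sigma_i\le\frac{Q^2}{Q^2-Q+1}\max_p\bigl(Q_1H(p)+(Q-Q_1)H(\pi p)\bigr).
\]
Since $H(p)\le H(\pi p)+\sum_r\pi p(r)\log t_r$, Jensen's inequality gives
\[
\alpha H(p)+(1-\alpha)H(\pi p)\le\log\sum_rt_r^\alpha=\dim_H\mathbf X\cdot\log M_2 .
\]
Thus $B_N^{Q^2\ell}$ has essential rank $O(N^{\dim_H\mathbf X+3\mu+O(1/Q)})$. Finally, $\|B_N\|\le1$ and $r^{Q^2\ell}\ge N^{-C}$, so Lemma~\ref{lem:rank}(a) applies.
\end{proof}

\section{A metric with an anisotropic trapped set}\label{sec:metric}

Put $k=n-2$ and write $\R^n=\R^2_x\times\R^k_z$, with dual variables $(\xi,\zeta)$. From now on $N$ is the number of vertices of a polygon.

\subsection{A one-way horseshoe in the plane}
Fix a radial $W\in C_c^\infty(\R^2)$ that is positive on the open unit disc and zero elsewhere. For small $\eta>0$, consider the Hamiltonian $\frac12(|\xi|^2+\eta W)$ at energy $\frac12$. A ray with unit direction $e$ has signed impact parameter $y=e\wedge x$. By rotational symmetry it leaves the bump with the same $y$, turned counterclockwise by an angle $\theta_\eta(y)$. As $\eta\to0$,
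\[
\theta_\eta/\eta\ \longrightarrow\ \theta_*(y)=-\tfrac12\,\partial_y\!\int W(s,y)\,ds\qquad\text{in }C^1 .
\]

The function $\theta_*$ is odd, nonzero and supported in $[-1,1]$. Choose a regular value $c_*\in(\frac23\max\theta_*,\max\theta_*)$. It has $q\ge2$ preimages. For large $N$, take $\eta=2\pi/(Nc_*)$ and $\theta=\theta_\eta$. Then
\begin{equation}\label{eq:theta}
\max|\theta|<3\pi/N,
\end{equation}
and $\Theta=\theta-2\pi/N$ has exactly $q$ zeros $y^{(1)},\dots,y^{(q)}$, all simple. As $N\to\infty$, they converge to the preimages of $c_*$.

Let $x_j$, $j\in\mathbb Z_N$, be the vertices of a regular polygon of side $L$, centered at $0$ and numbered counterclockwise. Let $R_L=|x_j|$, let $e_j=(x_j-x_{j-1})/L$, and put
\[
V(x)=\eta\sum_jW(x-x_j).
\]
We describe a ray going from the bump at $x_{j-1}$ to the bump at $x_j$ by its impact parameter $y_j$ relative to $x_j$ and its angle $\alpha_j$ with $e_j$. The next ray is $(y_{j+1},\alpha_{j+1})=F(y_j,\alpha_j)$, where
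\[
\alpha_{j+1}=\alpha_j+\Theta(y_j),\qquad y_{j+1}=y_j+L\sin\alpha_{j+1}.
\]
The map $F$ preserves area. Let $K_0$ be its maximal invariant set in $\{|y|<1,\ |\alpha|<\frac\pi2\}$. It parametrizes the orbits that visit the bumps in counterclockwise order for all time.

\begin{lemma}[Planar horseshoe]\label{lem:plane}
For large $L$, the set $K_0$ is hyperbolic, with expansion between $cL$ and $CL$ per step. Its points correspond bijectively to sequences $\omega\in\{1,\dots,q\}^{\mathbb Z}$, through $y_j=y^{(\omega_j)}+O(1/L)$. It is bi-Lipschitz equivalent to a product $K^u\times K^s$, whose factors are coded by the future and the past of $\omega$. Both factors are Ahlfors regular of the same dimension $\delta_0=\delta_0(L)$, and $\delta_0\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Orbits in $K_0$ are the solutions with $|y_j|<1$ of
\[
\Theta(y_j)=\arcsin\frac{y_{j+1}-y_j}L-\arcsin\frac{y_j-y_{j-1}}L .
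\]
The right side is $O(1/L)$, so each $y_j$ is within $O(1/L)$ of a zero of $\Theta$. Once $\omega$ is prescribed, we invert $\Theta$ near these zeros and obtain a contraction of $\ell^\infty(\mathbb Z)$. This gives the coding.

The linearized equation reads
\[
\frac{\dot y_{j+1}}{\cos\alpha_{j+1}}+\frac{\dot y_{j-1}}{\cos\alpha_j}=\bigl(L\Theta'(y_j)+O(1)\bigr)\dot y_j .
\]
Hence the cone $|\dot y_j|\ge|\dot y_{j-1}|$ is invariant and is expanded by a factor between $cL$ and $CL$. The same holds for the opposite cone in backward time.

For a smooth horseshoe on a surface, the stable and unstable holonomies are Lipschitz. The two slices are dynamically defined Cantor sets, hence Ahlfors regular, with dimensions given by Bowen's formula \cite[Chapter 4 and Appendix 1]{PT}. The two dimensions agree because $F$ preserves area, and they are at most $\log q/\log(cL)$.
\end{proof}

\subsection{The metric}
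We use a parameter $\rho\in[q^{1/(2\delta)},q^{1/\delta}]$, to be fixed at the very end. All estimates below are uniform in $\rho$. Since $2\delta<k$, we have $\rho^k>q$. Put $R=3q^{2/\delta}$. We next choose a small $\beta>0$ and a large multiple $N$ of $k$, both depending only on $W$, $c_*$, $\delta$ and $n$. After that we take $L$ large. The notation $o(1)$ refers to $L\to\infty$.

Let $\vartheta$ be the polar angle in $\R^2$, let $\vartheta_j$ be its value at $x_j$, and put $\kappa=\frac N{2\pi}\log\rho$. Take $\varrho\in C_c^\infty((\frac14,4))$ equal to $1$ on $[\frac12,2]$, and define the one-form
\[
a=\kappa\,\varrho(|x|/R_L)\,d\vartheta .
\]
It satisfies $|a|\le C/L$ and $|\partial a|\le C/L^2$.

Let $\mathbf e_j$ be the standard basis of $\R^k$, with the index taken modulo $k$. Take $\sigma\in C_c^\infty((-3,-2))$ with $\int\sigma=1$. Take $f\in C_c^\infty((-2,2))$, independent of $N$, with $f=i$ near $y^{(i)}$ for each $i$. On the disc $\mathbb D_j=\{|x-x_j|\le4\}$, write $x=x_j+se_j+ye_j^\perp$ and define the $\R^k$-valued one-form
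\[
b=\beta\,e^{\kappa(\vartheta-\vartheta_j-\pi/N)}f(y)\,\sigma(s)\,ds\ \mathbf e_j .
\]
Outside these discs, put $b=0$. Note that $b$ vanishes for $|x-x_j|\le2$.

Let $\chi$ and $\psi$ be smooth radial functions on $\R^k$ with values in $[0,1]$. We require that $\chi=1$ for $|z|\le1$, that $\chi=0$ for $|z|\ge2$, and that the radial derivative of $\chi$ is negative in between. We require that $\psi=1$ for $|z|\le R$ and $\psi=0$ for $|z|\ge2R$. Define
\begin{equation}\label{eq:metric}
g=\bigl(1-V(x)\chi(z)\bigr)\bigl(|dx|^2+|dz-\mathcal B|^2\bigr),\qquad\mathcal B=\psi(z)\,(z\,a+b).
\end{equation}
This metric is Euclidean outside the convex set $\mathcal O=\{|x|\le4R_L,\ |z|\le2R\}$. So all trapped geodesics stay in $\mathcal O$.

Put $v=\xi+\zeta\cdot\mathcal B$. By the Maupertuis principle, the geodesic flow on $S^*\R^n$ is a time change of the flow of $H=\frac12(|v|^2+|\zeta|^2+V\chi)$ on $\{H=\frac12\}$. Along the latter flow,
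\begin{equation}\label{eq:flow}
\dot x=v,\qquad\dot z=\zeta+\mathcal B(v),\qquad\dot\zeta=-\nabla_z\bigl(\zeta\cdot\mathcal B\bigr)(v)-\tfrac12V\nabla\chi .
\end{equation}
On an orbit with $\zeta\equiv0$ and $|z|\le1$, the pair $(x,\xi)$ follows the planar flow of $\frac12(|\xi|^2+V)$, and
\begin{equation}\label{eq:lift}
\dot z=a(\dot x)\,z+b(\dot x).
\end{equation}

\subsection{The trapped set}

\begin{proposition}[Trapped set]\label{prop:trapped}
For large $L$, we have $K=K_+\sqcup K_-$, where $K_-$ is the time reversal of $K_+$. The set $K_+$ consists of the orbits such that $\zeta\equiv0$, the pair $(x,\xi)$ is a planar orbit given by a point of $K_0$, and $z$ is the unique bounded solution of \eqref{eq:lift}. On $K$ we have $|z|\le\frac12$.
\end{proposition}

\begin{proof}
\emph{Step 1. Passing a vertex.} As $L\to\infty$, the Hamiltonian near $x_j$ converges, after a rigid motion, to a Hamiltonian $H_\infty$ with a single bump at $0$ and with $a=0$. It differs from the free Hamiltonian only over $\{|x|\le4,\ |z|\le2R\}$, and there by $O(\eta+\beta)$ in $C^2$. For small $\beta$ and large $N$, all its orbits are therefore nearly straight and leave this set in both time directions.

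Consider an orbit of $H_\infty$ on which $z$ is bounded. Then $\zeta=0$ for large $|t|$. The orbit meets the open unit disc in at most one time interval. Outside this interval, $\zeta$ satisfies a homogeneous linear equation, so $\zeta=0$ there. Inside it, $\dot z=\zeta$ and $\ddot z=-\frac12V\nabla\chi(z)$, an outward radial force. Since $\dot z$ vanishes at both ends of the interval, this force vanishes identically.

Thus $\zeta\equiv0$, and the ray is either undeflected or deflected by $\theta(y)$. If the deflection is nonzero, then $|z|\le1$ in the unit disc, and hence $|z|\le\frac32$ on the whole orbit.

By compactness, the following holds for large $L$. Whenever a trapped orbit of $H$ is over $\mathbb D_j$, it is $o(1)$-close to such an orbit of $H_\infty$ on any fixed time interval.

\emph{Step 2. Flights.} Outside the discs $\mathbb D_j$, we have $|\mathcal B|+|\partial_z\mathcal B|\le C/L$ and $|\partial_x\mathcal B|\le C/L^2$. Therefore
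\[
\dot z=\zeta+O(1/L),\qquad\dot\zeta=O(|\zeta|/L),\qquad\dot v=O(|\zeta|/L^2+|\zeta|^2/L).
\]
Suppose that a trapped orbit never meets a disc. On a time interval of length $cL$, the vector $\zeta$ changes by at most half of its size, while $z$ stays bounded. So $\zeta=O(1/L)$. But then the orbit is nearly straight and leaves $\mathcal O$, a contradiction.

So every trapped orbit meets a disc. By Step 1 it leaves that disc, in each time direction, with $\zeta=o(1)$. During the following flight, and for times $O(L)$, we have $\zeta=o(1)$, and $v$ changes by $o(1)$. Since the orbit stays in $\mathcal O$, it reaches another disc along a path whose direction is $o(1)$-close to that of a chord of the polygon.

The turning angle between the chords $x_{j-p}x_j$ and $x_jx_{j+p'}$, where $1\le p,p'\le N-1$, is $\pi(p+p')/N$ modulo $2\pi$. By Step 1 and \eqref{eq:theta}, we must have $p=p'=1$ or $p=p'=N-1$. Thus the orbit goes around the polygon in one direction for all time, and it is deflected at every vertex. In particular $|z|\le2$ over the discs. Also, $a(\dot x)=\kappa\dot\vartheta$ has a constant sign, and its integral over a flight is $\pm\log\rho+o(1)$.

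\emph{Step 3. We have $|z|<R$.} During a flight $\mathcal B=\psi za$. So $Q=z\cdot\zeta$ satisfies
\[
\dot Q=|\zeta|^2-(z\cdot\nabla\psi)\,a(\dot x)\,Q,\qquad
\tfrac12\tfrac d{dt}|z|^2=Q+\psi\,a(\dot x)|z|^2 .
\]
Suppose that $|z|=R$ and $Q\ge0$ at some time. Then $Q\ge0$ for the rest of the flight. So the flight ends with $|z|\ge R/\rho^2\ge3$, which contradicts Step 2. If $Q\le0$, we argue in backward time.

\emph{Step 4. We have $\zeta\equiv0$.} By Step 2, equation \eqref{eq:lift} along the path $x(t)$ has a unique bounded solution $z_*$. Summing a geometric series gives $|z_*|\le C\beta\le\frac12$, where $C$ does not depend on $N$ or $L$. Put $w=z-z_*$. By Step 3, $\psi=1$ along the orbit, so \eqref{eq:flow} becomes
\[
\dot w=\zeta+a(\dot x)w,\qquad\dot\zeta=-a(\dot x)\zeta-\tfrac12V\nabla\chi .
\]
The vector $-\nabla\chi$ is a nonnegative multiple of $z$ and vanishes for $|z|\le1$. Hence $-w\cdot\nabla\chi\ge0$, and
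\[
\tfrac d{dt}(w\cdot\zeta)\ge|\zeta|^2 .
\]
Since $w\cdot\zeta$ is bounded, $\zeta$ is square integrable. Being Lipschitz, it tends to $0$ as $t\to\pm\infty$. So the monotone function $w\cdot\zeta$ tends to $0$ at both ends, and $\zeta\equiv0$. Now $w$ is a bounded solution of $\dot w=a(\dot x)w$, so $w\equiv0$.

This shows that every trapped orbit has the stated form. Conversely, the bound $|z_*|\le\frac12$ shows that every orbit given by $K_0$ lifts to a trapped orbit.
\end{proof}

\subsection{Hyperbolicity and dimension}

\begin{proposition}[Dimension]\label{prop:dim}
The set $K$ is uniformly hyperbolic, and it is Ahlfors regular of dimension $1+\delta_0+\log q/\log\rho$.
\end{proposition}

\begin{proof}
It suffices to treat $K_+$. We use the Poincar\'e sections $\Sigma_j=\{\vartheta=\vartheta_j-\pi/N\}$, with coordinates $(y,\alpha,z,\zeta)$. Equation \eqref{eq:lift} says that $d(e^{-\kappa\vartheta}z)=e^{-\kappa\vartheta}b$. A planar orbit with code $\omega$ crosses $\supp b\cap\mathbb D_j$ once, in the region where $f=\omega_j$. So on $\{\zeta=0\}$ near $K_+$, the map from $\Sigma_j$ to $\Sigma_{j+1}$ is
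\begin{equation}\label{eq:return}
(y,\alpha,z)\longmapsto\bigl(F(y,\alpha),\ \rho z+\beta\omega_j\mathbf e_j\bigr).
\end{equation}
Near $K_+$ we also have $\dot\zeta=-\kappa\dot\vartheta\,\zeta$, so $\zeta$ is mapped to $\zeta/\rho$. The differential of the full map is thus block triangular, with diagonal blocks $\rho I_k$, $DF$ and $\rho^{-1}I_k$. An extension of uniformly hyperbolic cocycles is uniformly hyperbolic. This proves the first claim.

By \eqref{eq:return}, the point of $K_+\cap\Sigma_0$ with code $\omega$ has
\[
z(\omega)=-\beta\sum_{j\ge0}\rho^{-j-1}\omega_j\mathbf e_j .
\]
Suppose that the futures of $\omega$ and $\omega'$ first differ at index $j$. The $\mathbf e_j$-component of $z(\omega)-z(\omega')$ has size at least
\[
\beta\rho^{-j-1}\Bigl(1-\frac{q-1}{\rho^k-1}\Bigr),
\]
which is positive since $\rho^k>q$. Hence $|z(\omega)-z(\omega')|\asymp\rho^{-j}$. So the set $\mathbf Z$ of all values $z(\omega)$ is Ahlfors regular of dimension $\log q/\log\rho$.

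The corresponding points of $K^u$ are at distance $O((cL)^{-j})=O(\rho^{-j})$. The $K^u$-coordinate is therefore a Lipschitz function of $z$. By Lemma~\ref{lem:plane}, the set $K_+\cap\Sigma_0$ is bi-Lipschitz equivalent to $\mathbf Z\times K^s$. The flow direction adds $1$ to the dimension.
\end{proof}

The number $\delta_0$ does not depend on $\rho$. We now fix $L$ so large that $\delta_0<\min(\delta,\varepsilon)$, and then choose $\rho$ by
\begin{equation}\label{eq:rho}
\log q/\log\rho=2\delta-\delta_0 .
\end{equation}
This value lies in the allowed range, and it gives $\dim K=2\delta+1$.

\section{Propagation of singularities and the rank bound}\label{sec:prop}

Let $g$ be the metric just constructed. Fix a small $\mu>0$ and put $\nu=\frac12-\mu$. Let $P=f_0(-h^2\Delta_g)$, where $f_0\in C_c^\infty(\R)$ is real and $f_0(s)=\sqrt s$ on $[10^{-2},10^2]$. Then $P$ is a pseudodifferential operator. Denote its principal symbol by $p$, its Hamilton flow by $\varphi^t$, and put $U(t)=e^{-itP/h}$. On the range of $\Psi_h=\Psi(h\sqrt{-\Delta_g})$, this is the half-wave propagator. At the frequencies we use, $\varphi^t$ is the homogeneous geodesic flow.

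Let $\mathbf K_\pm$ be the part of the cone over $K_\pm$ on which $\frac14\le|(\xi,\zeta)|_g\le4$, and put $\mathbf K=\mathbf K_+\cup\mathbf K_-$. Let $\Gamma_+$ and $\Gamma_-$ be the cones of covectors whose geodesics are bounded in the past and in the future, respectively.

The set $K$ is hyperbolic and locally maximal. Near $\mathbf K$, the sets $\Gamma_\pm$ are therefore unions of local unstable and stable manifolds. We use the following standard consequence (compare \cite{Sj,SZ2}). For every large $t_0$, all points $\mathbf p$ sufficiently close to $\mathbf K$ satisfy
\begin{equation}\label{eq:contract}
\begin{gathered}
d(\varphi^{\pm t_0}\mathbf p,\Gamma_\pm)\le\tfrac12\,d(\mathbf p,\Gamma_\pm),\\
d(\mathbf p,\Gamma_+\cap\Gamma_-)\le C\bigl(d(\mathbf p,\Gamma_+)+d(\mathbf p,\Gamma_-)\bigr).
\end{gathered}
\end{equation}

We fix $t_0$ as follows. Let
\[
\mathcal G=\{R_L/2<|x|<2R_L,\ |z|<1\},\qquad\Gamma_+^0=\Gamma_+\cap\{\tfrac13\le|(\xi,\zeta)|_g\le3\}.
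\]
On $\mathbf K_+$ we have $H_p\vartheta>0$. Choose $c\in C_c^\infty(T^*\R^n;[0,1])$ equal to $1$ near $\mathbf K_+$, with support very close to $\mathbf K_+$. The backward orbits of $\mathcal S=\supp c\cap\Gamma_+^0$ then stay over a compact subset of $\mathcal G$, in a region where $H_p\vartheta$ has a positive lower bound, and they converge uniformly to $\mathbf K_+$. We take $t_0$ so large that \eqref{eq:contract} holds and
\begin{equation}\label{eq:t0}
\varphi^{-t_0}(\mathcal S)\subset\operatorname{int}\{c=1\},\qquad
\kappa\int_{-t_0}^0H_p\vartheta\circ\varphi^s\,ds\ge2\quad\text{on }\mathcal S.
\end{equation}

Finally, fix a real $\phi\in C_c^\infty(\R^n)$, and put
\[
J=3\lceil\log(1/h)\rceil,\qquad u_j=U(jt_0)\Psi_h\phi .
\]
Each $u_j$ is an operator on $L^2$. The statements below remain true if $\Psi$ is replaced by any other real function in $C_c^\infty((\frac13,3))$.

\subsection{Localization near the trapped set}

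\begin{proposition}[Long-time propagation]\label{prop:loc}
\leavevmode
\begin{enumerate}
\item[(a)] If $c'\in C_c^\infty(T^*\R^n)$ is independent of $h$ and $\supp c'\cap\Gamma_+^0=\emptyset$, then $\Op(c')u_j=\hinf$ uniformly for $J/2\le j\le J$.
\item[(b)] Let $\Psi'\in C_c^\infty((\frac13,3))$ be real and equal to $1$ on $\supp\Psi$. There are symbols $e_\pm\in S_\nu$, supported within $Ch^\nu$ of $\mathbf K_\pm$, such that
\[
\phi\,U(2Jt_0)\Psi_h\phi=\phi\,\Psi'_h\,U(Jt_0)\Op(e_++e_-)\,u_J+\hinf .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E_0=\{(x,z)\in\supp\phi,\ \frac13\le|(\xi,\zeta)|_g\le3\}$. Let $E_{j+1}$ be the $h^\nu$-neighborhood of $\varphi^{t_0}(E_j)$. By mollification we find symbols $\chi_j$, bounded in $S_\nu$, such that $\chi_j=1$ near $E_j$ and $\supp\chi_j$ lies within $c_0h^\nu$ of $E_j$. If $c_0$ is small, then $\varphi^{t_0}(\supp\chi_j)\subset E_{j+1}$.

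Egorov's theorem gives $(1-\Op\chi_{j+1})U(t_0)\Op\chi_j=\hinf$. This is uniform in $j$, because $g$ is Euclidean at infinity. In an induction on $j$, the error grows by at most a constant factor at each step, so the total loss is a fixed power of $h$. Thus
\begin{equation}\label{eq:chain}
u_j=\Op(\chi_j)u_j+\hinf\qquad(0\le j\le J).
\end{equation}

Call a sequence $(\mathbf p_i)$ of length $O(J)$ a \emph{chain} if $d(\mathbf p_{i+1},\varphi^{t_0}\mathbf p_i)\le Ch^\nu$. Every point of $\supp\chi_j$ is the end of a chain starting in $E_0$. Along a chain, $|(\xi,\zeta)|_g$ changes by $O(Jh^\nu)$. A chain that is moving outward in the Euclidean region does not return. So a chain with both ends in a fixed compact set stays in a fixed compact set.

It follows that any limit, as $h\to0$, of points of $\supp\chi_j$ with $j\ge J/2$ has a bounded backward orbit and lies in $\Gamma_+^0$. Together with \eqref{eq:chain}, this proves (a).

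For (b), apply \eqref{eq:chain} to $u_J$, and its time-reversed version to the adjoint of $\phi\Psi_h'U(Jt_0)$. The product of the two cutoffs is $\Op(e)+\hinf$, where $e\in S_\nu$. Every point of $\supp e$ is the midpoint of a chain of length $2J$ from $E_0$ to $E_0$.

By compactness, all but a bounded number of points at each end of such a chain lie in the neighborhood of $\mathbf K$ where \eqref{eq:contract} holds. Iterating the first line of \eqref{eq:contract}, we see that the midpoint is within $C(2^{-J}+h^\nu)\le C'h^\nu$ of both $\Gamma_+$ and $\Gamma_-$. By the second line it is within $C''h^\nu$ of $\mathbf K$. We split $e$ according to the two components of $\mathbf K$.
\end{proof}

\subsection{Smoothness along the fibers}
Proposition~\ref{prop:loc} alone leads to the usual fractal Weyl bound. The next result is special to our metric. It localizes $\zeta$ almost down to the scale $h$.

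\begin{proposition}[Smoothness in $z$]\label{prop:smooth}
Let $c_1\in C_c^\infty(\operatorname{int}\{c=1\})$, and let $\varpi\in C_c^\infty(\R^k)$ equal $1$ near $0$. Then
\[
\Op(c_1)u_J=\varpi(h^\mu D_z)\Op(c_1)u_J+\hinf .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Local Killing fields.} On a sector of $\mathcal G$, choose a branch of $\vartheta$ and put $z'=e^{-\kappa\vartheta}z$. By \eqref{eq:metric},
\[
g=(1-V(x))\bigl(|dx|^2+e^{2\kappa\vartheta}|dz'-e^{-\kappa\vartheta}b|^2\bigr).
\]
The coefficients do not depend on $z'$. So the fields $\partial_{z'_l}=e^{\kappa\vartheta}\partial_{z_l}$ commute with $\Delta_g$ on the sector. The full symbol of $P$ is determined locally by $g$, so they also commute with $P$ microlocally there.

Fix $l$ and an integer $m\ge1$. Since $(e^{\kappa\vartheta}\partial_{z_l})^m=e^{m\kappa\vartheta}\partial_{z_l}^m$, we obtain, microlocally over $\mathcal G$,
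\[
(hD_{z_l})^mP=P_m(hD_{z_l})^m,\qquad P_m=e^{-m\kappa\vartheta}Pe^{m\kappa\vartheta}.
\]
The operator $P_m$ does not depend on the branch of $\vartheta$. It has the form $P-ih\Op(d_m)$, where $d_m=m\kappa H_p\vartheta+O(h)$. Multiplying $d_m$ by a cutoff that equals $1$ near the backward orbits of $\mathcal S$, we obtain a globally defined operator, still denoted $P_m$.

Put $U_m(t)=e^{-itP_m/h}$. By Egorov's theorem, $U_m(t_0)U(-t_0)$ is a pseudodifferential operator. Near $\mathcal S$ its principal symbol is
\[
\exp\Bigl(-m\kappa\int_{-t_0}^0H_p\vartheta\circ\varphi^s\,ds\Bigr).
\]

\emph{Step 2. One-step estimate.} Choose $c_2\in C_c^\infty(T^*\R^n;[0,1])$ equal to $1$ near $\mathcal S$, with support very close to $\mathcal S$. By \eqref{eq:t0}, we may assume that $\varphi^{-t_0}(\supp c_2)\subset\operatorname{int}\{c=1\}$, and that the above symbol is at most $e^{-m}$ on $\supp c_2$.

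Put $w_j=(hD_{z_l})^mu_j$. These operators are bounded uniformly in $h$ and $j$. For $J/2\le j<J$,
\begin{align*}
\Op(c)w_{j+1}&=\Op(c)\Op(c_2)w_{j+1}+\hinf\\
&=\Op(c)\Op(c_2)U_m(t_0)\Op(c)w_j+\hinf .
\end{align*}
The first equality is Proposition~\ref{prop:loc}(a). The second follows from Step 1 and Duhamel's formula, since the backward orbits of $\supp c_2$ stay over $\mathcal G$ for time $t_0$ and end where $c=1$. For small $h$ we conclude that
\[
\|\Op(c)w_{j+1}\|\le2e^{-m}\|\Op(c)w_j\|+\hinf .
\]

\emph{Step 3. Iteration.} Apply this estimate to the last $J/3=\lceil\log(1/h)\rceil$ steps. We get $\|\Op(c)w_J\|\le C_mh^{m-1}$, that is,
\[
\|\Op(c)D_{z_l}^mu_J\|\le C_mh^{-1}.
\]
The power of $h$ does not depend on $m$, and the bound is trivial for $m=0$. The commutators of $D_{z_l}$ with $\Op(c_1)$ are quantizations of derivatives of $c_1$, which are supported in $\operatorname{int}\{c=1\}$. So the Leibniz rule gives $\|D_{z_l}^m\Op(c_1)u_J\|\le C_mh^{-1}$ for all $l$ and $m$. Therefore
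\[
\bigl\|(1-\varpi(h^\mu D_z))\Op(c_1)u_J\bigr\|\le C_mh^{m\mu-1}\quad\text{for every }m.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The statements about the trapped set follow from Proposition~\ref{prop:dim} and \eqref{eq:rho}. It remains to bound the essential rank of the two terms in Proposition~\ref{prop:loc}(b).

Let $\mathbf K_0\subset T^*\R^2$ be the projection of $\mathbf K_+$ to the variables $(x,\xi)$. It is obtained from the planar horseshoe $K_0$ by adding the flow direction and the dilations in $\xi$. By Lemma~\ref{lem:plane}, its $r$-neighborhood has volume $O(r^{2-2\delta_0})$.

Choose $e_0\in S_\nu(T^*\R^2)$, supported within $Ch^\nu$ of $\mathbf K_0$ and equal to $1$ near the projection of $\supp e_+$. Choose $\chi_0\in C_c^\infty(\R^k)$ equal to $1$ for $|z|\le1$, and choose $c_1=1$ near $\mathbf K_+$. Define
\[
\mathcal Q=\Op(e_0)\otimes\chi_0(z)\varpi(h^\mu D_z)\quad\text{on }L^2(\R^2)\otimes L^2(\R^k).
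\]
The $S_\nu$ calculus and Proposition~\ref{prop:smooth} give
\begin{equation}\label{eq:factor}
\begin{aligned}
\Op(e_+)u_J&=\Op(e_+)\bigl(\Op(e_0)\otimes\chi_0\bigr)\Op(c_1)u_J+\hinf\\
&=\Op(e_+)\,\mathcal Q\,\Op(c_1)u_J+\hinf .
\end{aligned}
\end{equation}

Let $\mathcal Q'$ be defined in the same way as $\mathcal Q$, with slightly larger cutoffs. Then $\mathcal Q=\mathcal Q'\mathcal Q+\hinf$. For the second tensor factor, this uses the semiclassical calculus with parameter $h^\mu$. The squared Hilbert--Schmidt norm of $\mathcal Q'$ is bounded by a product of phase space volumes:
\[
\|\mathcal Q'\|_{\rm HS}^2\le Ch^{-2}\,h^{\nu(2-2\delta_0)}\,h^{-k\mu}\le Ch^{-A},\qquad A=1+\delta_0+(k+2)\mu .
\]
By Lemma~\ref{lem:rank}(b) and \eqref{eq:factor}, the operator $\Op(e_+)u_J$ has essential rank $O(h^{-A})$.

For the other term we use the transpose, that is, the complex conjugate of the adjoint. It fixes $U(t)$, $\Psi'_h$ and $\phi$, and it reverses the sign of $(\xi,\zeta)$ in symbols. So the transpose of $\phi\Psi_h'U(Jt_0)\Op(e_-)$ equals
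\[
\Op(\tilde e)\,U(Jt_0)\Psi'_h\phi+\hinf,
\]
where $\tilde e\in S_\nu$ is supported within $Ch^\nu$ of $\mathbf K_+$. The preceding argument, with $\Psi'$ in place of $\Psi$, shows that it has essential rank $O(h^{-A})$.

Thus \eqref{eq:cutprop}, with $t(h)=2Jt_0$, has essential rank $O(h^{-A})$. Proposition~\ref{prop:reduction} gives
\[
\mathcal N_g(T,\gamma)\le C_{\gamma,\mu}T^{1+\delta_0+(k+3)\mu}
\]
for every $\gamma>0$. Since $\delta_0<\varepsilon$, the theorem follows by taking $\mu$ small. \qed

\end{document}
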